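\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Norm}[1]{\lVert #1\rVert_{\mathcal H}}
\newcommand{\iprod}[2]{\langle #1,#2\rangle}
\newcommand{\err}{\mathsf{err}}
\newcommand{\dof}{\mathsf{dof}}
\newcommand{\mmse}{\mathsf{mmse}}
\newcommand{\ii}{\mathsf{i}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\op}{o_{\mathbf P}}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator*{\argmin}{arg\,min}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{assumption}{Assumption}

\begin{document}

\title[Optimal risk of convex M-estimation]{Convex M-estimation with arbitrary loss and penalty: the exact optimal risk in high dimensions}
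\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Gaussian linear model $Y=X\mu_0+\xi\in\R^m$ with $\mu_0\in\R^n$ and $m/n\to\delta$, we determine the smallest risk that can be reached by minimizing a convex function of the coefficients and the residuals. If the signal and the noise have i.i.d.\ coordinates with laws $\pi$ and $\nu$ of finite variance, the optimal risk is $r_*^2$, where $r_*$ is the unique positive solution of
\[
r^2=\omega^2-\omega^4\,\ii_\pi(\omega),\qquad \omega^{-2}=\delta\,\ii_\nu(r),
\]
or zero if there is none. Here $\ii_Q(\tau)$ is the antitonic Fisher information of $Q*\mathcal N(0,\tau^2)$. The lower bound needs no separability, symmetry, smoothness or growth condition, and it survives oracle selection among $e^{o(n)}$ convex programs. Explicit separable programs come arbitrarily close to it.

For Gaussian noise, this removes the bounded width assumption from the convex lower bound of Celentano and Montanari, and proves their conjecture that the bound is tight for every $\delta$. It also shows that no such convex program improves on the Donoho--Tanner threshold for sparse signals with symmetric continuous amplitudes, and it identifies the optimal convex loss for robust regression without log-concavity of the errors.

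The proof builds on Han's fixed point equation for constrained least squares, and on the monotonicity of the normalized error in the noise level that underlies it.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

Suppose we observe $X\in\R^{m\times n}$ and
\begin{equation}\label{model}
Y=X\mu_0+\xi,
\end{equation}
where $X$ has i.i.d.\ $\mathcal N(0,1/n)$ entries and $m/n\to\delta\in(0,\infty)$. The coordinates of $\mu_0$ and of $\xi$ are i.i.d.\ with laws $\pi$ and $\nu$. Most estimators in common use have the form
\begin{equation}\label{def:est}
\hat\mu_F\in\argmin_{\mu\in\R^n}F(\mu,Y-X\mu)
\end{equation}
for a convex function $F$. Examples are the Lasso, SLOPE, basis pursuit, their square-root and robust versions, and least squares under a convex constraint. For a given, sufficiently regular $F$, the limit of $n^{-1}\norm{\hat\mu_F-\mu_0}^2$ can be computed, cf.\ \cite{DM16,TAH18,CMW23}.

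This paper concerns the infimum of that limit over \emph{all} convex $F$, where $F$ may be designed with knowledge of $(\pi,\nu,\delta)$. Two lines of work give partial answers.
\begin{itemize}
\item Bean, Bickel, El Karoui and Yu \cite{BBEY13} found the optimal separable loss when there is no penalty and the errors are log-concave. Advani and Ganguli \cite{AG16} used the replica method to optimize a separable loss and penalty together, with optimizers that are convex under log-concavity. Bounds for ridge penalties appear in \cite{TPT21}. These results are expressed through the Fisher information, and in general it cannot be attained by a convex program without log-concavity.
\item Celentano and Montanari \cite{CM22} treated arbitrary $\pi$ and non-separable convex penalties, with the squared loss. They proved a lower bound that can lie strictly above the risk of Bayes approximate message passing (AMP). For $\delta\le1$ their bound is restricted to penalties of `$\delta$-bounded width', a condition on the degrees of freedom of the proximal map. They proved tightness under further conditions, in particular for $\delta>1$, and conjectured it in general. See \cite{Cel21} for the reduction of symmetric penalties to separable ones. Related limits for right-rotationally invariant designs, which we do not consider, are studied in \cite{TYR26}.
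\end{itemize}
These results leave the optimal risk undetermined in the undersampled case, even for the squared loss. They also leave open the best convex loss when the noise is not log-concave. Our goal is to answer both questions with one formula.

\subsection{The optimal risk}

We start from the work of Han \cite{Han22}. It shows that, under a non-degeneracy condition, the risk $r^2$ of least squares over a closed convex set solves
\begin{equation}\label{eq:han}
r^2=\err\Big(\sqrt{(r^2+\sigma^2)/\delta}\Big).
\end{equation}
Here $\sigma^2$ is the noise variance, and $\err(\tau)$ is the risk per coordinate of the same estimator in the Gaussian sequence model with noise level $\tau$. The solution is unique because $\err(\tau)/\tau^2$ is non-increasing.

We show that this structure survives optimization over all convex programs. For a law $Q$ on $\R$, let $p$ and $P$ be the density and the distribution function of $Q*\mathcal N(0,\tau^2)$. Let $\hat J$ be the least concave majorant of $J\equiv p\circ P^{-1}$ on $[0,1]$, and put
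\begin{equation}\label{def:i}
\ii_Q(\tau)\equiv\int_0^1\hat J'(t)^2\,dt,\qquad \err_Q(\tau)\equiv\tau^2-\tau^4\,\ii_Q(\tau).
\end{equation}
With $J$ in place of $\hat J$, these are the Fisher information and the Bayes risk of scalar denoising. The quantity $\ii$ is the antitonic information, introduced by Feng, Kao, Xu and Samworth \cite{FKXS24} for M-estimation in fixed dimension. Theorem \ref{thm:main} states that the optimal risk of \eqref{def:est} is the solution $r_*^2$ of
\begin{equation}\label{eq:fp}
r^2=\err_\pi\big(\omega(r)\big),\qquad \omega(r)\equiv\big(\delta\,\ii_\nu(r)\big)^{-1/2}.
\end{equation}
There are three regimes.
\begin{itemize}
\item (\emph{Regime I}) Equation \eqref{eq:fp} has no positive solution, and convex programs reach arbitrarily small risk.
\item (\emph{Regime II}) It has a solution $r_*$, and both $\pi*\mathcal N(0,\omega(r_*)^2)$ and $\nu*\mathcal N(0,r_*^2)$ are log-concave. Then convex programs match Bayes AMP.
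\item (\emph{Regime III}) It has a solution, and one of these two laws is not log-concave. Then every convex program is strictly worse than Bayes AMP.
\end{itemize}

\subsection{Examples}

Section \ref{sec:examples} treats (1) penalized least squares, where we settle the two questions of \cite{CM22} mentioned above, (2) sparse recovery from exact or sparsely corrupted measurements, and (3) unpenalized robust regression.

\subsection{Proof techniques}

The usual analysis of \eqref{def:est} through the Gaussian min-max theorem \cite{Gor88,TAH18} needs a gap in the objective that exceeds its fluctuations. An arbitrary convex $F$ need not have one. We therefore use only one sublevel set of $F$, at a median of the optimal value. This leaves a convex constrained problem, of the kind studied in \cite{Han22}, for which we only ask about feasibility.

Two ideas from \cite{Han22} then drive the proof. The first is the monotonicity of the normalized error, which we extend from a fixed projection to the optimal proximal map. It shows that \eqref{eq:fp} has a single crossing, so that no width assumption is needed to exclude a lower one. The second is that degeneracy of the residual is governed by the excess of the degrees of freedom over the normalized error, as in condition (R2) there. For the optimal denoiser this excess is zero, which gives tightness for all $\delta$.

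We also borrow the concave localized width of \cite{Cha14}, the formulation of the auxiliary problem in a space of random vectors from \cite{CMW23,BK23}, and the antitonic score of \cite{FKXS24}.

\subsection{Organization}

Sections \ref{sec:theory} and \ref{sec:examples} contain the general results and the examples. Section \ref{sec:denoise} records the properties of $\err_Q$ and $\ii_Q$ that we need. Section \ref{sec:outline} outlines the main proof, and Sections \ref{sec:main}--\ref{sec:pfdenoise} give the details. The appendix states the main results quoted from elsewhere.

\subsection{Notation}

The Euclidean norm and inner product are $\norm{\cdot}$ and $\iprod{\cdot}{\cdot}$. We write $\prox_f(y)=\argmin_x\{f(x)+\norm{x-y}^2/2\}$. The variables $Z\in\R$, $g\in\R^m$ and $h\in\R^n$ are standard Gaussian and independent of everything else. Limits are taken as $n\to\infty$ with $(\pi,\nu,\delta)$ fixed, and constants $c,C$ do not depend on $n$.

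\section{Theory}\label{sec:theory}

\subsection{Assumptions and further notation}

The following is in force throughout.

\begin{assumption}\label{ass}
In \eqref{model}, $X,\mu_0,\xi$ are independent and $m/n\to\delta\in(0,\infty)$. The laws $\pi,\nu$ have finite second moments, and $\pi$ is not a point mass.
\end{assumption}

The noiseless case is allowed. Let $\mathscr F_n$ be the class of proper, lower semicontinuous, convex functions $F:\R^n\times\R^m\to(-\infty,\infty]$. If \eqref{def:est} has several minimizers, $\hat\mu_F$ is the one of least norm. Put
\[
\mathcal R(F)\equiv n^{-1}\norm{\hat\mu_F-\mu_0}^2,
\]
with $\mathcal R(F)=\infty$ if there is no minimizer of finite objective value. A lower bound for $\mathcal R(F)$ is of course also a lower bound for the worst minimizer. Finally, let
\[
\dof_Q(\tau)\equiv\frac{\err_Q(\tau)}{\tau^2}=1-\tau^2\ii_Q(\tau),\qquad d(Q)\equiv\lim_{\tau\downarrow0}\dof_Q(\tau)\in[0,1].
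\]
The limit exists by Lemma \ref{lem:mono}. It plays the role of the statistical dimension of a tangent cone.

\subsection{The fixed point equation}

Equation \eqref{eq:fp} reads $\rho(r)=1$, where
\begin{equation}\label{def:rho}
\rho(r)\equiv\frac{\err_\pi(\omega(r))}{r^2}=\frac{\dof_\pi(\omega(r))}{\delta\,(1-\dof_\nu(r))}.
\end{equation}

\begin{proposition}\label{prop:fp}
The following hold.
\begin{enumerate}
\item The map $\rho$ is continuous and strictly decreasing on $(0,\infty)$, with limit $0$ at infinity. Hence there is a unique $r_*\in[0,\infty)$ such that $\rho>1$ on $(0,r_*)$ and $\rho<1$ on $(r_*,\infty)$.
\item $r_*=0$ if and only if $d(\pi)+\delta\,d(\nu)\le\delta$.
\end{enumerate}
\end{proposition}

\subsection{Abstract results}

\begin{theorem}\label{thm:main}
Suppose Assumption \ref{ass} holds.
\begin{enumerate}
\item Let $\mathscr A_n\subset\mathscr F_n$ be deterministic finite families with $\log|\mathscr A_n|=o(n)$. For every $0<r<r_*$,
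\[
\Prob\Big(\min_{F\in\mathscr A_n}\mathcal R(F)<r^2\Big)\to0.
\]
\item For every $r>r_*$ there are strongly convex $f,\ell:\R\to\R$ with Lipschitz derivatives, not depending on $n$, such that
\[
F(\mu,z)=\sum_{i=1}^nf(\mu_i)+\sum_{j=1}^m\ell(z_j)
\]
satisfies $\mathcal R(F)\to r^2$ in probability. If $\nu=\mathcal N(0,\sigma^2)$ with $\sigma\ge0$, one can take $\ell(z)=z^2/2$.
\end{enumerate}
\end{theorem}

Letting $r\downarrow r_*$ slowly in (2) gives a sequence of programs whose risk tends to $r_*^2$. The functions $f,\ell$ are constructed in \eqref{def:fl}.

Part (1) covers any data-driven choice from a grid of subexponential size, such as cross-validation over losses, penalties and tuning parameters. Together, the two parts show that nothing is gained by non-separable programs, or by coupling the loss with the penalty. The theorem concerns programs in which the data enter through the residual. It does not cover reweighting by a pilot fit or non-convex post-processing.

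\subsection{Connections to message passing}

Let $\mathsf I_Q(\tau)$ be the Fisher information of $Q*\mathcal N(0,\tau^2)$, so that $\mmse_Q(\tau)=\tau^2-\tau^4\mathsf I_Q(\tau)$ is the scalar Bayes risk. The state evolution of Bayes AMP \cite{Ran11} has the largest fixed point
\[
r_{\rm AMP}\equiv\sup\Big\{r>0:\ \mmse_\pi\big((\delta\,\mathsf I_\nu(r))^{-1/2}\big)\ge r^2\Big\},\qquad\sup\emptyset\equiv0.
\]

\begin{proposition}\label{prop:amp}
We have $r_{\rm AMP}\le r_*$. If $r_*>0$, equality holds if and only if both $\pi*\mathcal N(0,\omega(r_*)^2)$ and $\nu*\mathcal N(0,r_*^2)$ are log-concave.
\end{proposition}

For Gaussian noise, the log-concavity criterion is due to \cite{CM22}.

\section{Examples}\label{sec:examples}

\subsection{Penalized least squares}

Let $\nu=\mathcal N(0,\sigma^2)$ with $\sigma\ge0$. Then $\ii_\nu(r)=1/(r^2+\sigma^2)$, and \eqref{eq:fp} becomes \eqref{eq:han} with $\err_\pi$ in place of $\err$. By Lemmas \ref{lem:score} and \ref{lem:multi}, $\err_\pi(\tau)$ is the smallest risk per coordinate of a proximal map in the sequence model, in every dimension. So the convex lower bound of \cite{CM22}, for the class of all convex penalties, is
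\[
\delta\tau_*^2-\sigma^2,\qquad\text{where}\quad\tau_*^2\equiv\sup\{\tau^2:\ \delta\tau^2-\sigma^2<\err_\pi(\tau)\}.
\]

\begin{corollary}\label{cor:cm}
Let $\delta>0$ and $\sigma\ge0$. For every sequence of proper lower semicontinuous convex penalties, penalized least squares has $\mathcal R\ge\delta\tau_*^2-\sigma^2-\op(1)$. For some sequence of separable strongly convex penalties, $\mathcal R\to\delta\tau_*^2-\sigma^2$ in probability.
\end{corollary}

\subsection{Sparse recovery}

For $\epsilon\in(0,1)$, call $Q$ \emph{$\epsilon$-sparse} if its only atom is at $0$ and each open half-line $(-\infty,0)$, $(0,\infty)$ has mass $\epsilon/2$. The Donoho--Tanner threshold \cite{DT09}, in the form given in \cite{ALMT14}, is
\[
\delta_{\rm DT}(\epsilon)\equiv\inf_{t\ge0}\big\{\epsilon(1+t^2)+(1-\epsilon)\E(|Z|-t)_+^2\big\}.
\]

\begin{corollary}\label{cor:dt}
If $Q$ is $\epsilon$-sparse with finite variance, then $d(Q)=\delta_{\rm DT}(\epsilon)$. Consequently, for $\epsilon$-sparse $\pi$:
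\begin{enumerate}
\item Without noise, $r_*>0$ if and only if $\delta<\delta_{\rm DT}(\epsilon)$.
\item If $\nu$ is $\epsilon'$-sparse, $r_*>0$ if and only if $\delta\,(1-\delta_{\rm DT}(\epsilon'))<\delta_{\rm DT}(\epsilon)$.
\end{enumerate}
\end{corollary}

Basis pursuit recovers $\mu_0$ exactly when $\delta>\delta_{\rm DT}(\epsilon)$. Below this threshold, no program \eqref{def:est} is even consistent, although it may be tailored to the law of the amplitudes.

\subsection{Robust regression}

Let $\delta>1$ and suppose $\nu$ is not a point mass. By Lemmas \ref{lem:score} and \ref{lem:mono}, $r^2\ii_\nu(r)$ increases strictly to $1$. Let $r_0$ be the positive solution of
\[
\delta\,r^2\,\ii_\nu(r)=1,
\]
or $r_0=0$ if there is none.

\begin{corollary}\label{cor:robust}
Consider $F(\mu,z)=L_n(z)$ in $\mathscr F_n$ such that \eqref{def:est} has an a.s.\ unique minimizer. Then $\mathcal R(F)\ge r_0^2-\op(1)$. For every $r>r_0$, some fixed separable strongly convex loss has $\mathcal R(F)\to r^2$ in probability.
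\end{corollary}

For log-concave $\nu$ we have $\ii_\nu=\mathsf I_\nu$, and this is the formula of \cite{BBEY13}. In general it is the high dimensional counterpart of the efficiency bound in \cite{FKXS24}.

\section{The optimal denoising error}\label{sec:denoise}

In this section $Q$ has finite second moment, $U\sim Q$ and $V=U+\tau Z$. With the notation of \eqref{def:i}, let $\psi_{Q,\tau}\equiv-\hat J'\circ P$. Up to sign, this is the antitonic score of \cite{FKXS24}, where its extremal property (2) below is established. What we need in addition is the Lipschitz bound supplied by Gaussian smoothing.

\begin{lemma}\label{lem:score}
The following hold.
\begin{enumerate}
\item $\psi=\psi_{Q,\tau}$ is non-decreasing and $\tau^{-2}$-Lipschitz, and $\E\psi'(V)=\E\psi^2(V)=\ii_Q(\tau)$.
\item $\E q'(V)\le(\ii_Q(\tau)\,\E q^2(V))^{1/2}$ for every non-decreasing Lipschitz $q$.
\item $\err_Q(\tau)$ is the minimum of $\E(T(V)-U)^2$ over non-decreasing $1$-Lipschitz $T$. It is attained by $T_{Q,\tau}\equiv\mathrm{id}-\tau^2\psi$, and $\E T_{Q,\tau}'(V)=\dof_Q(\tau)$.
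\item $(\var(U)+\tau^2)^{-1}\le\ii_Q(\tau)\le\mathsf I_Q(\tau)$. The second inequality is an equality if and only if $V$ has a log-concave density.
\end{enumerate}
\end{lemma}

The next lemma is the analogue of \cite[Lemma 4.1]{Han22} for the optimal denoiser.

\begin{lemma}\label{lem:mono}
The map $\err_Q$ is non-decreasing, the maps $\dof_Q$ and $\ii_Q$ are non-increasing, and all three are continuous. If $Q$ is not a point mass, $\dof_Q$ is positive and strictly decreasing.
\end{lemma}

The scalar bounds extend to non-separable maps.

\begin{lemma}\label{lem:multi}
Let $\mathbf V=\mathbf U+\tau\mathbf Z\in\R^k$, where the pairs $(\mathbf U_i,\mathbf Z_i)$ are independent copies of $(U,Z)$. Let $T:\R^k\to\R^k$ be a random map independent of $(\mathbf U,\mathbf Z)$, with each $T_i$ non-decreasing and $1$-Lipschitz in its $i$-th argument. If $q=\mathbf V-T(\mathbf V)$ is square integrable, then
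\[
\E\norm{T(\mathbf V)-\mathbf U}^2\ge k\,\err_Q(\tau),\qquad
\E\iprod{\mathbf Z}{q}\le\tau\big(k\,\ii_Q(\tau)\,\E\norm q^2\big)^{1/2}.
\]
The coordinatewise condition holds for proximal maps, and for projections onto closed convex sets in any diagonal inner product.
\end{lemma}

\section{Proof outline of Theorem \ref{thm:main}}\label{sec:outline}

Write $(\mu,z)=(\mu_0+w,\xi+v)$. Then \eqref{def:est} minimizes $F$ subject to $Xw+v=0$. The Gaussian min-max theorem replaces this constraint by $\M(w,v)\ge0$, where
\begin{equation}\label{def:M}
\M(w,v)\equiv\frac{\iprod hw}{n}-\frac1{\sqrt n}\bigg\lVert\frac{\norm w}{\sqrt n}\,g-v\bigg\rVert.
\end{equation}
Suppose $\mathcal R(F)<r^2$ with probability that is not exponentially small. Let $K$ be the sublevel set of $F$ at a conditional median of the optimal value. Then neither of the following events has exponentially small probability:
\begin{enumerate}
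\item $K$ contains a point with $\M\ge0$ and $\norm w\le r\sqrt n$.
\item $K$ contains no point with $\M>0$.
\end{enumerate}
We show that this is impossible for $r<r_*$. Consider the largest margin in $K$ at radius $a$, in an averaged form. Its maximizer is a projection in a sequence model, so Lemmas \ref{lem:mono} and \ref{lem:multi} apply. They bound the derivative in $a$ from below by essentially $(a/\omega(a))(\sqrt{\rho(a)}-1)$, which is positive for $a<r_*$. A non-negative margin at radius at most $r$ thus forces a strictly positive margin further out.

For the upper bound, we choose $f,\ell$ whose proximal maps are small perturbations of the optimal denoisers, and verify that they solve the auxiliary problem.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{A good event and a coupling}

By the de la Vall\'ee-Poussin criterion, there is a continuous $\Psi\ge0$, integrable under $\pi$ and $\nu$, with $\Psi(x)/x^2\to\infty$ as $|x|\to\infty$. For large enough $C_0$, the event
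\[
\mathcal G\equiv\Big\{\sum_{i}\Psi(\mu_{0,i})+\sum_j\Psi(\xi_j)\le C_0n\Big\}
\]
has probability tending to $1$. Let $\zeta\equiv(\mu_0,\xi,g,h)$. We identify events with sets of values of $\zeta$.

\begin{lemma}\label{lem:couple}
The following hold, also along subsequences.
\begin{enumerate}
\item If $A\subset\mathcal G$ and $\Prob(A)\ge e^{-o(n)}$, then $\zeta$ can be coupled with a random $\zeta'\in A$ such that $\E\norm{\zeta-\zeta'}^2=o(n)$.
\item If $\phi_n$ are Lipschitz uniformly in $n$, then $\var(\phi_n(\zeta))=o(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). Let $\zeta'$ have the law of $\zeta$ given $A$. Its relative entropy with respect to the law of $\zeta$ is $-\log\Prob(A)=o(n)$. Lemma \ref{lem:marton} gives a coupling in which the expected number of differing coordinates is $o(n)$. With $t_L(x)=x^2\mathbf 1_{|x|>L}$,
\[
(\zeta_i-\zeta_i')^2\le4L^2\mathbf 1_{\zeta_i\ne\zeta_i'}+2t_L(\zeta_i)+2t_L(\zeta'_i).
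\]
It remains to check that the last two terms, summed and divided by $n$, vanish in expectation as $n\to\infty$ and then $L\to\infty$. For $\zeta$ this follows from the finite second moments. For the first two blocks of $\zeta'$ it follows from $\zeta'\in\mathcal G$. For its Gaussian blocks, the entropy inequality bounds the expected sum of $t_L(\zeta_i')$ by $-4\log\Prob(A)+4(m+n)\log\E e^{t_L(Z)/4}$, which suffices.

(2). Apply (1) to the intersections of $\mathcal G$ with $\{\phi_n\le\mathrm{med}\,\phi_n\}$ and with $\{\phi_n\ge\mathrm{med}\,\phi_n\}$. This gives $\E(\phi_n-\mathrm{med}\,\phi_n)^2=o(n)$.
\end{proof}

\subsection{The auxiliary problem for a convex set}

For a deterministic closed convex $K\subset\R^n\times\R^m$, write $K_0=K-(\mu_0,\xi)$ and
\begin{align*}
A(K,r)&\equiv\mathcal G\cap\big\{\M(w,v)\ge0\text{ for some }(w,v)\in K_0\text{ with }\norm w\le r\sqrt n\big\},\\
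B(K)&\equiv\mathcal G\cap\big\{\M(w,v)\le0\text{ for all }(w,v)\in K_0\big\}.
\end{align*}

\begin{proposition}\label{prop:key}
Let $0<r<r_*$. There is no sequence of closed convex sets $K$ such that, along a subsequence, both $A(K,r)$ and $B(K)$ have probability at least $e^{-o(n)}$.
\end{proposition}

\begin{proof}
Suppose there is one. For square integrable random vectors write $(x,y)\equiv n^{-1}\E\iprod xy$ and $\Norm x^2\equiv(x,x)$. Let $\mathcal K$ be the closed convex set of square integrable pairs $(w,v)$ that lie in $K_0$ almost surely.

\smallskip
\noindent(\textbf{Step 1}). We find $(w_0,v_0)\in\mathcal K$ and a number $0<a_0\le r+o(1)$ such that
\begin{equation}\label{eq:start}
\Norm{w_0}\le a_0,\qquad(h,w_0)-\Norm{a_0g-v_0}\ge-o(1).
\end{equation}
Since $\Prob(\norm h>2\sqrt n)\le e^{-n/2}$, we may add the condition $\norm h\le2\sqrt n$ to $A(K,r)$. Any point $(w,v)$ witnessing this event then has $(\norm w/\sqrt n,\iprod hw/n)\in[0,r]\times[0,2r]$. Split this rectangle into an $n\times n$ grid of equal cells. For some cell, the event $A'$ that there is a witness in that cell has probability at least $e^{-o(n)}$. Let $(\alpha,\beta)$ be the upper right corner of that cell.

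Take $\zeta'=(\mu_0',\xi',g',h')\in A'$ from Lemma \ref{lem:couple}. Moving it by at most $1$, we may assume that it takes values in a countable dense subset of $A'$. Choose a witness $(w',v')$ for each value. Then
\[
\frac{\norm{w'}}{\sqrt n}\le\alpha,\qquad
\frac{\iprod{h'}{w'}}n\ge\beta-\frac{2r}n,\qquad
\frac{\norm{\alpha g'-v'}}{\sqrt n}\le\beta+\frac{r\norm{g'}}{n^{3/2}}.
\]
The pair $(w_0,v_0)\equiv(w'+\mu_0'-\mu_0,\ v'+\xi'-\xi)$ belongs to $\mathcal K$. As $\Norm{\zeta-\zeta'}\to0$, it satisfies \eqref{eq:start} with $a_0=\max\{\alpha,\Norm{w_0}\}$.

\smallskip
\noindent(\textbf{Step 2}). Fix $r<r_1<r_2<r_*$, so that $a_0<r_1$ for large $n$. Put
\[
\kappa\equiv\int_{r_1}^{r_2}\frac a{\omega(a)}\big(\sqrt{\rho(a)}-1\big)\,da>0,
\]
and fix $\eta>0$ with $\eta(1+r_2^2)\le\kappa/4$ and $\eta<1/\omega(r_2)$. For $a\ge a_0$ define
\begin{align*}
\mathcal L(w,v;a)&\equiv(h,w)-\frac\eta2\Norm w^2-\sqrt{\Norm{ag-v}^2+\eta^2},\\
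W(a)&\equiv\max\big\{\mathcal L(w,v;a):\ (w,v)\in\mathcal K,\ \Norm w\le a\big\}.
\end{align*}
The function $\mathcal L$ is continuous and jointly concave, and on the feasible set it tends to $-\infty$ as $\Norm v\to\infty$. So the maximum is attained and $W$ is concave. By \eqref{eq:start},
\begin{equation}\label{eq:W0}
W(a_0)\ge-\eta-\eta r_2^2/2-o(1).
\end{equation}

Let $a\in(a_0,r_2]$ and let $(w,v)$ be a maximizer. Slater's condition holds at $(w_0,v_0)$, so the constraint $\Norm w^2/2\le a^2/2$ has a multiplier $\lambda\ge0$, with $\Norm w=a$ if $\lambda>0$. Put
\[
b\equiv\eta+\lambda,\qquad q\equiv ag-v,\qquad\gamma\equiv\sqrt{\Norm q^2+\eta^2}.
\]
The first order condition is
\begin{equation}\label{eq:foc}
(h-bw,\tilde w-w)+\gamma^{-1}(q,\tilde v-v)\le0\quad\text{for all }(\tilde w,\tilde v)\in\mathcal K.
\end{equation}
This says that $(w,v)$ is the projection of $(h/b,ag)$ onto $\mathcal K$, with weights $b$ and $\gamma^{-1}$ on the two blocks. That projection is computed pointwise. Hence, almost surely,
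\begin{equation}\label{eq:proj}
(\mu_0+w,\xi+v)=\argmin_{(\mu,z)\in K}\Big\{b\norm{\mu_0+h/b-\mu}^2+\gamma^{-1}\norm{\xi+ag-z}^2\Big\}.
\end{equation}
The numbers $a,b,\gamma$ and the set $K$ are deterministic. We may therefore apply Lemma \ref{lem:multi} to each block of \eqref{eq:proj}, treating the input of the other block as independent randomness. This gives
\begin{equation}\label{eq:two}
\err_\pi(1/b)\le\Norm w^2\le a^2,\qquad\frac{(g,q)}\gamma\le\frac a{\omega(a)}\sqrt{\frac m{n\delta}}.
\end{equation}

\smallskip
\noindent(\textbf{Step 3}). We show that $W(r_2)\ge\kappa/2$ for large $n$. Since $a<r_*$, we have $\err_\pi(1/b)\le a^2<\err_\pi(\omega(a))$, and so $1/b<\omega(a)$. The monotonicity of $\dof_\pi$ now yields
\[
a^2b^2\ge\dof_\pi(1/b)\ge\dof_\pi(\omega(a))=a^2\rho(a)/\omega(a)^2,
\]
that is,
\begin{equation}\label{eq:b}
b\ge\sqrt{\rho(a)}/\omega(a).
\end{equation}
Let $s(a)\equiv\lambda a-(g,q)/\gamma$. If $(\tilde w,\tilde v)$ is feasible at radius $\tilde a$, the concavity of $\mathcal L$ and \eqref{eq:foc} give
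\begin{align*}
\mathcal L(\tilde w,\tilde v;\tilde a)&\le W(a)+\lambda(w,\tilde w-w)-\gamma^{-1}(g,q)(\tilde a-a)\\
&\le W(a)+s(a)(\tilde a-a).
\end{align*}
So $s(a)$ is a supergradient of $W$ at $a$. By \eqref{eq:two} and \eqref{eq:b},
\[
s(a)\ge\frac a{\omega(a)}\Big(\sqrt{\rho(a)}-\sqrt{\frac m{n\delta}}\Big)-\eta a.
\]
Integrate over $(a_0,r_2)$, using $\rho>1$ and $a/\omega(a)\le\sqrt\delta$ there. With \eqref{eq:W0} we obtain
\[
W(r_2)\ge\kappa-\eta(1+r_2^2)-o(1)\ge\kappa/2.
\]

\smallskip
\noindent(\textbf{Step 4}). From now on $a=r_2$. By \eqref{eq:b} we have $b>\eta$, so $\lambda>0$ and $\Norm w=r_2$. Since $W(r_2)>0$, we have $\eta\le\gamma\le(h,w)\le r_2$. Moreover
\[
\lambda r_2\le s(r_2)+\Norm g\le\frac{W(r_2)-W(a_0)}{r_2-a_0}+\Norm g\le C.
\]
Thus $b$ and $\gamma$ stay in a compact subset of $(0,\infty)$. By \eqref{eq:proj}, $w$ and $v$ are Lipschitz functions of $\zeta$, uniformly in $n$.

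Couple $\zeta$ with $\zeta''\in B(K)$ as in Lemma \ref{lem:couple}. For each of the functions $x=w,q,g,h,h+w$, the two parts of that lemma give $n^{-1/2}\norm{x(\zeta'')}=\Norm x+\op(1)$. By polarization, the margin \eqref{def:M} of $(w(\zeta''),v(\zeta''))$, computed at $\zeta''$, equals
\[
(h,w)-\Norm q+\op(1)\ge W(r_2)+\op(1)\ge\kappa/2+\op(1).
\]
This contradicts $\zeta''\in B(K)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}-(1)}

By a union bound, it suffices to show that
\[
\limsup_n\ n^{-1}\log\sup_{F\in\mathscr F_n}\Prob\big(\mathcal G\cap\{\mathcal R(F)<r^2\}\big)<0.
\]
Suppose not. Along a subsequence there are then $F\in\mathscr F_n$ for which $\mathcal E\equiv\mathcal G\cap\{\mathcal R(F)<r^2\}$ has probability $p_n\ge e^{-o(n)}$.

Whenever \eqref{def:est} has a minimizer, the minimizer for $F+\epsilon\norm\mu^2$ converges to the one of least norm as $\epsilon\downarrow0$. By Fatou's lemma, we may therefore assume that $F$ is a convex function plus $\epsilon_n\norm\mu^2$ for some $\epsilon_n>0$, at the cost of a factor $2$ in $p_n$.

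Let $\hat t=\inf_\mu F(\mu,Y-X\mu)$, which is finite on $\mathcal E$. Let $t_0$ be a median of $\hat t$ given $\mathcal E$, and let $K=\{F\le t_0\}$. On $\mathcal E\cap\{\hat t\le t_0\}$, the set $K_0$ contains a solution of $Xw+v=0$ with $\norm w\le r\sqrt n$. Lemma \ref{lem:gordon}-(1), applied conditionally on $(\mu_0,\xi)$, gives $\Prob(A(K,r))\ge p_n/4$.

To bound $\Prob(B(K))$ we distinguish two cases.
\begin{itemize}
\item Suppose $K'=\{F<t_0\}$ is non-empty. It is then dense in $K$, and it is an increasing union of compact convex sets. On $\mathcal E\cap\{\hat t\ge t_0\}$, the set $K'-(\mu_0,\xi)$ contains no solution of $Xw+v=0$. Lemma \ref{lem:gordon}-(2) with $t=0$ and the continuity of $\M$ give $\Prob(B(K))\ge p_n/4$.
\item Otherwise $K$ is the set of global minimizers of $F$, and all its points have the same first component $\mu^\circ$. Then $\M\le\iprod h{\mu^\circ-\mu_0}/n$ on $K_0$, so $\Prob(B(K))\ge\Prob(\mathcal G)/2$.
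\end{itemize}
Both cases contradict Proposition \ref{prop:key}.\qed

\subsection{Proof of Theorem \ref{thm:main}-(2)}

\noindent(\textbf{Step 1}). We construct $f$ and $\ell$. Fix $r>r_*$ and write $\omega=\omega(r)$, so that $\err_\pi(\omega)<r^2$. Let $V=\xi_1+rZ$. For small $\eta>0$ put
\[
\psi\equiv\psi_{\nu,r}+\eta\,\mathrm{id},\qquad
\tau^2\equiv\frac{\E\psi^2(V)}{\delta\,(\E\psi'(V))^2},\qquad
T\equiv(1-2\eta)T_{\pi,\tau}+\eta\,\mathrm{id}+c_1.
\]
By Lemma \ref{lem:score}, $\tau\to\omega$ as $\eta\downarrow0$. For $c_1=0$, the error $\E(T(\mu_{0,1}+\tau Z)-\mu_{0,1})^2$ tends to $\err_\pi(\omega)$. So for small $\eta$ we can choose the constant $c_1$ to make this error equal to $r^2$.

Let $q\equiv c_2\psi$, with $c_2>0$ determined by
\begin{equation}\label{eq:match}
\delta\,\E q'(V)=\E T'(\mu_{0,1}+\tau Z).
\end{equation}
By Lemma \ref{lem:score}-(1)(3), as $\eta\downarrow0$,
\[
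c_2\to\frac{\dof_\pi(\omega)}{\delta\,\ii_\nu(r)}=\err_\pi(\omega)<r^2.
\]
Since $\eta\le\psi'\le r^{-2}+\eta$, we can fix $\eta$ so small that $q'$ takes values in a compact subset of $(0,1)$. The same is true of $T'$. With $\gamma\equiv(\delta\,\E q^2(V))^{1/2}$, define $f,\ell$ up to additive constants by
\begin{equation}\label{def:fl}
f'(T(y))=\frac{y-T(y)}\tau,\qquad\ell'(y-q(y))=\frac{q(y)}\gamma,\qquad y\in\R.
\end{equation}
Both $f'$ and $\ell'$ are increasing and bi-Lipschitz. If $\nu=\mathcal N(0,\sigma^2)$, then $q$ is linear, and a rescaling of $F$ makes $\ell(z)=z^2/2$.

\smallskip
\noindent(\textbf{Step 2}). We bound the optimal value from above. Write $H(w,v)=n^{-1}F(\mu_0+w,\xi+v)$ and, applying $T$ and $q$ coordinatewise,
\[
w^*=T(\mu_0+\tau h)-\mu_0,\qquad q^*=q(\xi+rg),\qquad v^*=rg-q^*.
\]
The definitions of $\tau$ and $\gamma$ give $\gamma=\tau\delta\,\E q'(V)$. By \eqref{eq:match}, Stein's identity and the law of large numbers,
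\begin{equation}\label{eq:lln}
\frac{\norm{w^*}}{\sqrt n}\to r,\qquad\frac{\norm{q^*}}{\sqrt n}\to\gamma,\qquad\frac{\iprod h{w^*}}n\to\gamma,\qquad\frac{\iprod g{q^*}}n\to\frac{r\gamma}\tau
\end{equation}
in probability. Likewise $H(w^*,v^*)$ converges to a constant $H_\infty$. By \eqref{eq:lln}, $\M(w^*,v^*)\to0$.

Fix $\epsilon\in(0,1)$. By Lemma \ref{lem:gordon}-(2), with probability tending to $1$ the compact convex set $\{H\le H_\infty+\epsilon\}$ contains a point with $\norm{Xw+v}\le\epsilon\sqrt n$. On this set $\norm{\mu_0+w}+\norm{\xi+v}\le C\sqrt n$, by strong convexity. As $\ell'$ is Lipschitz, this point satisfies $H(w,-Xw)\le H_\infty+C\epsilon$. Hence
\begin{equation}\label{eq:value}
\min_wH(w,-Xw)\le H_\infty+\op(1).
\end{equation}

\smallskip
\noindent(\textbf{Step 3}). We locate the minimizer. By \eqref{def:fl}, the differential of $H$ at $(w^*,v^*)$ is
\[
\Lambda(w,v)\equiv\frac1n\Big(\iprod{h-w^*/\tau}w+\frac{\iprod{q^*}v}\gamma\Big),
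\]
and \eqref{eq:lln} gives $\Lambda(w^*,v^*)\to0$. Bound the norm in \eqref{def:M} from below by the inner product with $q^*/\norm{q^*}$. Uniformly on $\{H\le H_\infty+1\}$, this gives
\[
\M(w,v)\le\frac{\iprod hw}n-\frac r\tau\cdot\frac{\norm w}{\sqrt n}+\frac{\iprod{q^*}v}{n\gamma}+\op(1)\le\Lambda(w,v)+\op(1),
\]
where the last step uses $\iprod{w^*}w\le\norm{w^*}\norm w$. By strong convexity, every point of this set with $\M(w,v)\ge0$ therefore satisfies
\[
H(w,v)\ge H_\infty+c\big(\norm w/\sqrt n-r\big)^2-\op(1).
\]
For small $\epsilon$, apply Lemma \ref{lem:gordon}-(1) to the compact set
\[
\big\{H\le H_\infty+c\epsilon^2/2,\ \big|\norm w/\sqrt n-r\big|\ge\epsilon\big\}.
\]
With probability tending to $1$ it contains no solution of $Xw+v=0$. Together with \eqref{eq:value}, this proves that $\mathcal R(F)\to r^2$.\qed

\section{Remaining proofs for Section \ref{sec:theory}}

\subsection{Proof of Proposition \ref{prop:fp}}

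(1). By Lemma \ref{lem:mono}, $\rho$ is continuous and $\omega$ is non-decreasing. In the last fraction of \eqref{def:rho}, the numerator is positive and non-increasing, and the denominator is positive and non-decreasing. If the denominator takes the same value at $r<r'$, then $\omega(r')=(r'/r)\,\omega(r)$, so the numerator decreases strictly. Finally $\rho(r)\le\var(\pi)/r^2$, because constant maps are allowed in Lemma \ref{lem:score}-(3).

(2). We have $r_*=0$ if and only if $\rho(0+)\le1$. If $d(\nu)<1$, then $\omega(0+)=0$ and $\rho(0+)=d(\pi)/(\delta(1-d(\nu)))$. If $d(\nu)=1$, then $\rho(0+)=\infty$, and the stated inequality fails because $d(\pi)>0$.\qed

\subsection{Proof of Proposition \ref{prop:amp}}

The map $\mmse_Q$ is continuous, and it is strictly increasing unless $Q$ is a point mass \cite{GWSV11}. By Lemma \ref{lem:score}-(4),
\[
\mmse_\pi\big((\delta\,\mathsf I_\nu(r))^{-1/2}\big)\le\mmse_\pi(\omega(r))\le\err_\pi(\omega(r))=r^2\rho(r).
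\]
So $r_{\rm AMP}\le r_*$. If $r_*>0$, then by continuity $r_{\rm AMP}=r_*$ exactly when both inequalities are equalities at $r_*$. Lemma \ref{lem:score}-(4) turns these equalities into the two log-concavity conditions.\qed

\section{Proofs for Section \ref{sec:examples}}

\begin{proof}[Proof of Corollary \ref{cor:cm}]
Substitute $r^2=\delta\tau^2-\sigma^2$ in Proposition \ref{prop:fp}-(1) to get $r_*^2=\delta\tau_*^2-\sigma^2$. Then apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dt}]
By Proposition \ref{prop:fp}-(2), and since a point mass has $d=0$, it suffices to compute $d(Q)$. By Lemma \ref{lem:score}-(3),
\[
\dof_Q(\tau)=\min_S\E\big(Z-S(U/\tau+Z)\big)^2,
\]
the minimum being over non-decreasing $1$-Lipschitz $S$. Taking $S$ to be truncation to $[-t,t]$ and letting $\tau\downarrow0$ gives $d(Q)\le\delta_{\rm DT}(\epsilon)$.

Conversely, let $S_\tau$ be a minimizer and $N_\tau=S_\tau(U/\tau+Z)$, so that $\E N_\tau^2\le4$. The atom at $0$ forces $S_\tau(0)$ to be bounded. Along a sequence $\tau\downarrow0$, $S_\tau$ thus converges locally uniformly to some $S$. Let $t_\pm=\sup(\pm S)_+\in[0,\infty]$. By Fatou's lemma and monotonicity,
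\begin{align*}
\liminf\E\big[(Z-N_\tau)^2;U=0\big]&\ge(1-\epsilon)\big(\E(Z-t_+)_+^2+\E(Z-t_-)_+^2\big),\\
\liminf\E\big[N_\tau^2;U\ne0\big]&\ge\epsilon\,(t_+^2+t_-^2)/2.
\end{align*}
Next we show that $\E[ZN_\tau;U\ne0]\to0$. Since $Q$ has no other atom, the supremum $\theta_\tau$ of the sub-density of $U/\tau+Z$ on $\{U\ne0\}$ tends to $0$. If $N_\tau$ is truncated to $[-L,L]$, Stein's identity places the expectation in $[0,2L\theta_\tau]$. The truncation error is at most $2\,\E[Z^2;|N_\tau|>L]^{1/2}$, which tends to $0$ as $L\to\infty$, uniformly in $\tau$. Adding the contributions,
\[
d(Q)\ge\frac12\sum_{\pm}\big\{\epsilon(1+t_\pm^2)+(1-\epsilon)\E(|Z|-t_\pm)_+^2\big\}\ge\delta_{\rm DT}(\epsilon).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:robust}]
The law of $\hat\mu_F-\mu_0$ does not depend on $\mu_0$, so we may take $\pi=\mathcal N(0,s^2)$. Then $\dof_\pi(\tau)=s^2/(s^2+\tau^2)$. If $0<r<r_0$, we have $\rho(r)\to1/(\delta r^2\ii_\nu(r))>1$ as $s\to\infty$. Theorem \ref{thm:main}-(1), with $s$ large, gives the lower bound.

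Let $r>r_0$ and $V=\xi_1+rZ$. Put $\psi=\psi_{\nu,r}+\eta\,\mathrm{id}+c_1$. Since $\delta r^2\ii_\nu(r)>1$, for small $\eta>0$ we can choose $c_1$ such that $\E\psi^2(V)=\delta r^2(\E\psi'(V))^2$. Then $q=\psi/(\delta\,\E\psi'(V))$ satisfies $\delta\,\E q'(V)=1$ and $\delta\,\E q^2(V)=r^2$. Its derivative is bounded away from $0$, and
\[
q'\le\frac{r^{-2}+\eta}{\delta\,(\ii_\nu(r)+\eta)}<1.
\]
Define $\ell$ by $\ell'(y-q(y))=q(y)$ and apply Lemma \ref{lem:dm}.
\end{proof}

\section{Proofs for Section \ref{sec:denoise}}\label{sec:pfdenoise}

\begin{proof}[Proof of Lemma \ref{lem:score}]
Let $s=-p'/p=-J'\circ P$. Then $s'(y)=\tau^{-2}-\tau^{-4}\var(U\mid V=y)\le\tau^{-2}$.

The function $J$ is smooth on $(0,1)$, continuous on $[0,1]$ and zero at the endpoints. So $\hat J$ is continuous, vanishes at the endpoints, and is affine on each component of $\{\hat J>J\}$. At an interior contact point it is differentiable with derivative $J'$. Hence $\psi$ is continuous and non-decreasing, equals $s$ on $\mathcal C=\{y:\hat J(P(y))=p(y)\}$, and is locally constant off $\mathcal C$. If $y<y'$ and $\psi(y)<\psi(y')$, there are thus $x\le x'$ in $\mathcal C\cap[y,y']$ with
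\[
\psi(y')-\psi(y)=s(x')-s(x)\le\tau^{-2}(y'-y).
\]

Let $q$ be non-decreasing and Lipschitz. Since $\hat J(P(y))=\int_y^\infty\psi p=-\int_{-\infty}^y\psi p$, integration by parts gives
\[
\E q(V)\psi(V)=\int q'\cdot(\hat J\circ P)\ge\int q'p=\E q'(V).
\]
The boundary terms vanish because $\E V^2<\infty$. Equality holds for $q=\psi$, since $\psi'=0$ off $\mathcal C$. Also $\E\psi^2(V)=\ii_Q(\tau)$, as $P(V)$ is uniform. This proves (1), and (2) follows by the Cauchy--Schwarz inequality.

For (3), write $T=\mathrm{id}-q$. By Stein's identity and the last display,
\[
\E(T(V)-U)^2=\tau^2-2\tau^2\E q'(V)+\E q^2(V)\ge\err_Q(\tau)+\E\big(q(V)-\tau^2\psi(V)\big)^2,
\]
with equality at $q=\tau^2\psi$. By (1) this choice is admissible, and $\E T'(V)=1-\tau^2\ii_Q(\tau)$.

For (4), take $q(y)=y-\E V$ in (2) to get the first inequality. Since $\E s(V)\psi(V)=\E\psi'(V)$, we have $\E(s(V)-\psi(V))^2=\mathsf I_Q(\tau)-\ii_Q(\tau)$. This vanishes exactly when $J$ is concave, that is, when $s$ is non-decreasing.
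\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mono}]
The non-decreasing $1$-Lipschitz maps of $\R$ are exactly the proximal maps of proper lower semicontinuous convex functions \cite{Mor65}. For such a function $f$, let $w_\tau=\prox_{\tau f}(U+\tau Z)-U$. Then $Z-w_\tau/\tau\in\partial f(U+w_\tau)$. For $\tau<\tau'$, the monotonicity of $\partial f$ gives
\[
(w_\tau/\tau-w_{\tau'}/\tau')(w_{\tau'}-w_\tau)\ge0,
\]
so $w_{\tau'}$ lies between $w_\tau$ and $(\tau'/\tau)w_\tau$. Choosing $f$ to be optimal first at $\tau'$ and then at $\tau$, we get
\[
\err_Q(\tau)\le\err_Q(\tau')\le(\tau'/\tau)^2\err_Q(\tau).
\]
This gives the monotonicity of $\err_Q$ and $\dof_Q$, and the continuity of all three maps.

Suppose $Q$ is not a point mass. Then $\err_Q\ge\mmse_Q>0$. If the second inequality above were an equality, the function $f$ that is optimal at $\tau$ would satisfy $w_\tau/\tau=w_{\tau'}/\tau'$ almost surely. With $D_\tau=(\mathrm{id}-\prox_{\tau f})/\tau$, this means
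\[
D_\tau(y)=D_{\tau'}\big((\tau'/\tau)y+(1-\tau'/\tau)u\big)
\]
for all $y\in\R$ and all $u$ in the support of $Q$. Two distinct values of $u$ make the monotone function $D_{\tau'}$ periodic, hence constant. Then $w_\tau-\tau Z$ is constant and $\err_Q(\tau)\ge\tau^2$, which contradicts $\ii_Q(\tau)>0$.

Finally, let $q(y)=\E\psi_{Q,\tau'}(y+\sqrt{\tau'^2-\tau^2}\,Z)$. Then $\E q'(V)=\ii_Q(\tau')$ and $\E q^2(V)\le\ii_Q(\tau')$. Lemma \ref{lem:score}-(2) gives $\ii_Q(\tau')\le\ii_Q(\tau)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:multi}]
Condition on $T$ and on all pairs except the $i$-th. Lemma \ref{lem:score}-(3) bounds the error of the $i$-th coordinate. Stein's identity and Lemma \ref{lem:score}-(2) bound the conditional expectation of $\mathbf Z_iq_i$. Take expectations, sum over $i$, and use the Cauchy--Schwarz inequality for the second claim.

Proximal maps and projections $\Pi$ are firmly non-expansive in the inner product that defines them. If it is diagonal, then for $t>0$ the increment $\Delta=\Pi_i(y+te_i)-\Pi_i(y)$ satisfies $t\Delta\ge\Delta^2$, so $0\le\Delta\le t$.
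\end{proof}

\appendix

\section{Some technical tools}

\begin{lemma}\label{lem:gordon}
Let $S\subset\R^n\times\R^m$ be deterministic, and let $\M$ be as in \eqref{def:M}.
\begin{enumerate}
\item If $S$ is closed, then
\[
\Prob(Xw+v=0\text{ for some }(w,v)\in S)\le2\,\Prob(\M\ge0\text{ somewhere on }S).
\]
\item If $S$ is an increasing union of compact convex sets and $t\ge0$, then
\[
\Prob(\norm{Xw+v}>t\sqrt n\text{ on }S)\le2\,\Prob(\M<-t\text{ on }S).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the convex Gaussian min-max theorem \cite[Theorem 6.1]{TAH18}. Let $G$ be a standard Gaussian matrix, let $w,u$ range over compact sets, and let $R$ be continuous. Put
\[
\Phi=\min_w\max_u\{u^\top Gw+R(w,u)\},\quad
\phi=\min_w\max_u\{\norm w\iprod gu-\norm u\iprod hw+R(w,u)\}.
\]
The theorem states that $\Prob(\Phi\le t)\le2\Prob(\phi\le t)$ for all $t$. If the sets are convex and $R$ is convex-concave, also $\Prob(\Phi>t)\le2\Prob(\phi>t)$. The minimum may include a further variable $v$ that enters only $R$: append Gaussian columns acting on $\epsilon v$ and let $\epsilon\downarrow0$.

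For compact $S$, apply this to $-n^{-1/2}u^\top(Xw+v)$ with $(w,v)\in S$ and $\norm u\le1$. The two values are $\min_Sn^{-1/2}\norm{Xw+v}$ and $\min_S(-\M)_+$. The general case follows by monotone limits.
\end{proof}

\begin{lemma}[\cite{Mar86}]\label{lem:marton}
Let $\zeta\in\R^N$ have independent coordinates, and let the law of $\zeta'$ have relative entropy $D$ with respect to that of $\zeta$. There is a coupling with $\sum_i\Prob(\zeta_i\ne\zeta_i')\le\sqrt{ND/2}$.
\end{lemma}

The last result is used only for the upper bound in Corollary \ref{cor:robust}. We state it in the scaling of \eqref{model}.

\begin{lemma}[{\cite[Section 4]{DM16}}]\label{lem:dm}
Let $\delta>1$, let $\ell$ be strongly convex with Lipschitz derivative, and let $q=\mathrm{id}-\prox_\ell$. Suppose $r>0$ satisfies $\delta\,\E q'(\xi_1+rZ)=1$ and $\delta\,\E q^2(\xi_1+rZ)=r^2$. Then $F(\mu,z)=\sum_j\ell(z_j)$ has $\mathcal R(F)\to r^2$ in probability.
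\end{lemma}

\end{document}
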